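\documentclass[11pt,reqno]{amsart}
\usepackage[margin=3.2cm]{geometry}
\usepackage{amssymb,amsmath,amsthm,enumitem,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\ad}{ad}

\title[Gaps between Laplace eigenvalues]{Gaps between Laplace eigenvalues:\\
a logarithmic form of Helton's theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $(M,g)$ be a closed Riemannian manifold and let $\lambda_j$ be the eigenvalues of
$\sqrt{-\Delta_g}$. By Helton's theorem, they can cluster along an arithmetic progression only if
all geodesics are closed, but the theorem gives no rate. We prove that
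\[
\lambda_{j+1}-\lambda_j=O\big(1/\log\lambda_j\big)
\]
on every surface that has a non-closed geodesic, and for every metric on a manifold whose universal
cover is not a compact manifold with singly generated cohomology. This is the rate known in negative
curvature. On an arbitrary manifold with a non-closed geodesic, the bound holds on an unbounded
sequence of ranges $[\mu,\mu^2]$. Consequently, a manifold with $o(\lambda\log\lambda)$ distinct
eigenvalues below $\lambda$ has periodic geodesic flow. The main step is a quantitative version of
Wadsley's theorem.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a smooth, closed, connected Riemannian manifold of dimension $n\ge2$, and let
$\lambda_0\le\lambda_1\le\dots$ be the eigenvalues of $\sqrt{-\Delta_g}$, repeated according to
multiplicity. This article is about how short a window must be before it can miss the spectrum. We
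therefore consider the gaps $\lambda_{j+1}-\lambda_j$ and the counting function
\begin{equation}\label{e:N}
N(\lambda;w):=\#\{j:\ |\lambda_j-\lambda|\le w\}.
\end{equation}

The sharp Weyl law \cite{Ho68} shows that the gaps are always $O(1)$. Nothing better is true when
all geodesics are closed. In that case they have a common period $L$, by a theorem of Wadsley
\cite{Wad}, and the eigenvalues cluster along an arithmetic progression of step $2\pi/L$
\cite{DG,CdV}. In the opposite direction, Helton \cite{Hel} (see also \cite{Gui}) proved that if one
geodesic is not closed, then the differences $\lambda_i-\lambda_j$ are dense in $\R$. This dichotomy
is qualitative. It leaves open how large the gaps can be when the flow is not periodic.

Rates are known under further hypotheses on the dynamics. If there are no conjugate points, the
remainder estimate of B\'erard \cite{Ber,Bon} implies
\begin{equation}\label{e:gap}
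\lambda_{j+1}-\lambda_j=O\big(1/\log\lambda_j\big),
\end{equation}
and we know of no better bound even for compact hyperbolic surfaces. Improved remainders, and hence
bounds on the gaps, also hold when the nearly periodic geodesics have quantitatively small measure
\cite{Vol,CGweyl}. A hyperbolic closed geodesic produces eigenvalues in logarithmic windows through
the quasimodes that it carries \cite{CP,EN}. To our knowledge, no rate has been obtained from
non-periodicity alone, or from the topology of $M$ alone. We prove results of both kinds.

Write $\varphi_t$ for the geodesic flow on $S^*M$ and put
$\Lambda_{\max}:=\inf_{t>0}t^{-1}\log\sup_{S^*M}\|d\varphi_t\|$.

\begin{theorem}\label{t:main}
Suppose that $(M,g)$ has a geodesic that is not closed, and that one of the following holds.
\begin{enumerate}[label=\textbf{\Alph*.}]
\item $n=2$.
\item $\pi_1(M)$ is infinite, or the integral cohomology ring of the universal cover of $M$ is not
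generated by one element.
\item $\Lambda_{\max}>0$.
\item There is a closed geodesic whose linearized Poincar\'e map either has finite order or has
unbounded powers.
\end{enumerate}
Then for every $\e>0$ there is $C>0$ such that, for all large $\lambda$,
\begin{equation}\label{e:count}
N\Big(\lambda;\frac{C}{\log\lambda}\Big)\ge\lambda^{n-1-\e}.
\end{equation}
In particular, \eqref{e:gap} holds.
\end{theorem}

Thus on a surface there are only two possibilities: either the gaps do not tend to zero, or they
satisfy \eqref{e:gap}. In case \textbf{B} a non-closed geodesic always exists, by the
Bott--Samelson theorem \cite{Bes}, so the conclusion holds for \emph{every} metric on $M$.

The next result needs none of the hypotheses \textbf{A}--\textbf{D}. Let $D(\lambda)$ be the number
of \emph{distinct} values $\lambda_j\le\lambda$.

\begin{theorem}\label{t:all}
Suppose that $(M,g)$ has a geodesic that is not closed. Then for every $\e>0$ there are $C>0$ and a
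sequence $\mu_k\to\infty$ such that \eqref{e:count} holds for all $\lambda\in[\mu_k,\mu_k^2]$.
In particular,
\[
\limsup_{\lambda\to\infty}\frac{D(\lambda)}{\lambda\log\lambda}>0 .
\]
\end{theorem}

Zelditch \cite{Zel} showed that a metric on the sphere with the multiplicities of the round one has
periodic geodesic flow. Such a metric has $D(\lambda)=O(\lambda)$. By Theorem~\ref{t:all}, the weaker
assumption $D(\lambda)=o(\lambda\log\lambda)$ already forces periodicity, on any manifold.

\begin{remark}\label{r:left}
Theorem~\ref{t:main} does not reach every non-periodic metric when $n\ge3$. The proof shows that a
metric violating \eqref{e:count} would have to violate each of \textbf{B}--\textbf{D}, and that its
flow would return to the identity faster than any exponential (Definition~\ref{d:rapid}). We do not
decide whether a non-periodic Riemannian metric of this kind exists. For such a metric we prove only
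Theorem~\ref{t:all}. We also make no claim that the rate \eqref{e:gap} is optimal.
\end{remark}

\subsection{Results on nearly periodic flows}

The estimate behind both theorems involves only the principal symbol. Let $P$ be a classical,
self-adjoint, elliptic pseudodifferential operator of order one on $M$, with principal symbol $p>0$.
We keep the notation $\lambda_j$ and \eqref{e:N} for its eigenvalues, and set
\begin{equation}\label{e:flow}
\Sigma:=\{p=1\}\subset T^*M,\qquad \varphi_t:=\exp(tH_p)|_\Sigma,\qquad \alpha:=\xi\,dx|_\Sigma .
\end{equation}
Then $\Sigma$ is compact and connected, and $\varphi_t$ is the Reeb flow of $\alpha$. Fix a
Riemannian distance $d$ on $\Sigma$ and a sufficiently small $\tau\in(0,1)$, depending on $P$.

\begin{theorem}\label{t:window}
There is an absolute constant $K>0$ with the following property. For every $0<\e<1$ there are
$c,\kappa>0$ such that, if
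\[
1\le T\le c\log\lambda\qquad\text{and}\qquad N(\lambda;K/T)<\lambda^{n-1-\e},
\]
then there is $L\in[\tau/2,T+1]$ with
$\sup_{\rho\in\Sigma}d(\varphi_L(\rho),\rho)\le\lambda^{-\kappa}$.
\end{theorem}

So a single sparse window forces the whole flow to be polynomially close to the identity at one time.
The proof has an analytic part and a dynamical part. The analytic part uses sets that do not loop
back to themselves before a logarithmic time, together with Egorov's theorem. We take this technique
from Canzani and Galkowski \cite{CGbeams,CGav,CGweyl}, who use it to bound eigenfunctions and Weyl
remainders from above. For upper bounds, such sets must cover most of the relevant part of phase
space. For a lower bound on \eqref{e:N}, one very small set suffices. Hence a sparse window forces
every orbit to nearly close, at a time that may depend on the orbit. The dynamical part replaces
these times by a single one.

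\begin{theorem}\label{t:wadsley}
Let $V$ be a smooth vector field on a closed, connected Riemannian manifold $X$ of dimension at least
two. Suppose that its flow $\varphi_t$ preserves a smooth one-form $\alpha$ with $\alpha(V)=1$. For
every sufficiently small $\tau>0$ there is $C_0\ge1$ such that the following holds for $T\ge1$ and
$0<\delta\le e^{-C_0T}$. If every $x\in X$ satisfies $d(\varphi_t(x),x)\le\delta$ for some
$t\in[\tau,T]$, then there is $L\in[\tau/2,T+1]$ such that
\[
\sup_{x\in X}d(\varphi_L(x),x)\le e^{C_0T}\delta^{1/2}.
\]
\end{theorem}

This is a quantitative counterpart of the theorems of Montgomery \cite{Mon} and Wadsley \cite{Wad} on
pointwise periodic systems. It matters that $L\le T+1$ and that the loss is only exponential in $T$.
A common multiple of all the return times could be exponentially large in $T$, and would not give
\eqref{e:gap}.

\begin{remark}
Theorem~\ref{t:all} and cases \textbf{B}--\textbf{D} of Theorem~\ref{t:main} hold, with the same
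proofs, for every $P$ as above whose flow is not periodic. Case \textbf{A} holds for every $P$ with
principal symbol $|\xi|_g$, but not for all $P$. On the round two-sphere, let
$P=\sqrt{-\Delta+1/4}+\gamma D_\theta$, where $\theta$ is the longitude and $0<\gamma<1/2$ is
irrational. This operator quantizes Katok's example \cite{Kat}, and its eigenvalues are
$k+\frac12+\gamma m$ with $|m|\le k$. If $|\gamma-a/q|\le\eta$, then those below $1/(8q\eta)$ lie
within $1/(4q)$ of $\frac12+\frac1q\mathbb Z$. For suitable Liouville numbers $\gamma$, the gaps
therefore tend to zero more slowly than any prescribed rate.
\end{remark}

\subsection{Outline of the paper}
Section~\ref{s:dyn} contains the dynamical part and proves Theorem~\ref{t:wadsley}.
Section~\ref{s:ana} contains the analytic part. The two are combined in Section~\ref{s:all}, which
proves Theorems~\ref{t:all} and~\ref{t:window}. In Section~\ref{s:rapid} we find obstructions to fast
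returns to the identity and deduce Theorem~\ref{t:main}.

\subsection{Index of notation}
The symbols $N(\lambda;w)$, $(\Sigma,\varphi_t,\alpha)$ and $u_t$ are defined in \eqref{e:N},
\eqref{e:flow} and \eqref{e:u}. We write $B(y,r)$ for a geodesic ball and
$\langle s\rangle=(1+s^2)^{1/2}$. In the proofs, $C$ is a constant that depends only on the flow and
$\tau$ (and on $P$ in Section~\ref{s:ana}) and may change from line to line. Constants with a
subscript are fixed. We always have $T\ge1$, so a factor such as $CT^2$ can be absorbed into $e^{CT}$.

\section{From nearly closed orbits to a common period}\label{s:dyn}

Let $X$, $V$, $\alpha$ be as in Theorem~\ref{t:wadsley} and let $m=\dim X$. Changing $d$ by a bounded
factor, we may assume that $X$ is a submanifold of a Euclidean space with the induced metric. Put
\begin{equation}\label{e:u}
u_t(x):=\varphi_t(x)-x,
\end{equation}
so that $|u_t(x)|\le d(\varphi_t(x),x)\le C|u_t(x)|$. Since $V$ has no zeros, for small $\tau$ we have
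\begin{equation}\label{e:short}
|u_t(x)|\ge |t|/C,\qquad x\in X,\quad |t|\le\tau .
\end{equation}
By Gr\"onwall's inequality, for $t,t'\in[0,T+3]$,
\begin{equation}\label{e:gron}
\|u_t\|_{C^2}\le e^{CT},\qquad \|u_t-u_{t'}\|_{C^1}\le e^{CT}|t-t'| .
\end{equation}
Taylor's formula then gives $r_0\in(0,1)$ such that, for $0<r\le r_0$ and $t\in[0,T+3]$, the bound
$|u_t|\le\eta$ on $B(y,r)$ implies
\begin{equation}\label{e:taylor}
|u_t|\le C\eta+e^{CT}r^2\quad\text{and}\quad |du_t|\le C\eta/r+e^{CT}r\qquad\text{on }B(y,3r).
\end{equation}

\begin{definition}
The flow is \emph{$(T,r)$-closing} if every $x\in X$ satisfies $|u_t(x)|\le r^2$ for some
$t\in[\tau,T]$.
\end{definition}

We first show that one time works on a whole ball of radius comparable to $r$. This is the only place
where $\alpha$ is used.

\begin{lemma}\label{l:local}
There is $C_1>0$ such that the following holds. If $r\le e^{-C_1T}$ and the flow is $(T,r)$-closing,
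then for every $y\in X$ there is $L'\in[\tau/2,T+1]$ with $|u_{L'}|\le e^{C_1T}r^2$ on $B(y,2r)$.
\end{lemma}

\begin{proof}
Take coordinates $(s,z)\in\R\times\R^{m-1}$ centered at $y$ in which $V=\partial_s$. By compactness,
the size of the chart and the bounds on its derivatives can be taken uniform in $y$. The assumptions
on $\alpha$ give $\alpha=ds+\beta$, where $\beta$ is a one-form in $z$ alone.

Cover $[\tau,T]$ by at most $CT$ closed subintervals of length at most $\tau$. For one of them, say
$I$, the compact set
\[
Z:=\{z:\ |z|\le r,\ |u_t(0,z)|\le r^2\text{ for some }t\in I\}
\]
has measure at least $r^{m-1}/(CT)$. For each $z\in Z$ choose such a time $t(z)$, and let $t_0$ be
one of these times. By \eqref{e:gron}, $|u_{t(z)}(y)|\le e^{CT}r$. Applying \eqref{e:short} at the
point $\varphi_{t_0}(y)$, we obtain $|t(z)-t_0|\le e^{CT}r$ for all $z\in Z$.

If $C_1$ is large, $\varphi_{t_0}$ maps the region $\{|s|,|z|\le Cr\}$ into the chart. It commutes
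with the flow, so on this region
\[
\varphi_{t_0}(s,z)=(s+\vartheta(z),f(z)),\qquad
|\vartheta(0)|\le e^{CT}r,\qquad \|\vartheta\|_{C^2}+\|f\|_{C^2}\le e^{CT}.
\]
For $z\in Z$ we have $\varphi_{t(z)}(0,z)=(t(z)-t_0+\vartheta(z),f(z))$, and hence
$|f(z)-z|\le Cr^2$. Thus the first order Taylor polynomial $A$ of $f(z)-z$ at $0$ satisfies
$|A|\le e^{CT}r^2$ on $Z$. For a non-zero real affine function $a$, the set
$\{|z|\le r:\ |a(z)|\le\eta\}$ has measure at most $Cr^{m-1}\eta/\sup_{|z|\le r}|a|$. Applied to the
components of $A$, this yields $\sup_{|z|\le r}|A|\le e^{CT}r^2$. Therefore
\[
|f(z)-z|\le e^{CT}r^2,\qquad |df(z)-\mathrm{Id}|\le e^{CT}r,\qquad |z|\le Cr .
\]
The identity $\varphi_{t_0}^*\alpha=\alpha$ reads $d\vartheta=\beta-f^*\beta$. So
$|d\vartheta|\le e^{CT}r$ and $|\vartheta(z)-\vartheta(0)|\le e^{CT}r^2$ for $|z|\le Cr$. Now put
$L':=t_0-\vartheta(0)$. Since
$\varphi_{L'}(s,z)=(s+\vartheta(z)-\vartheta(0),f(z))$, the lemma follows.
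\end{proof}

The next lemma compares two approximate periods $L$ and $L'$. After a small correction, $L$ becomes
nearly as accurate as $L'$. The last step of the proof is the familiar argument showing that a map
which is $C^1$-close to the identity cannot have small finite order.

\begin{lemma}\label{l:root}
There is $C_2\ge1$ such that the following holds. Given $L,L'\in[\tau/4,T+2]$, there is $L''$,
depending only on $L$ and $L'$, with this property. Suppose that $0<R\le r_0$, that
$0\le\eta'\le\eta\le e^{-C_2T}R$, and that on a ball $B(y,R)$
\[
|u_L|\le\eta,\qquad |du_L|\le e^{-C_2T},\qquad |u_{L'}|\le\eta'.
\]
Then $|L''-L|\le C_2T^2\eta$, and $|u_{L''}|\le C_2T\eta'$ on $B(y,R/2)$.
\end{lemma}

\begin{proof}
By Dirichlet's theorem there are integers $k,l$ with $1\le k\le CT$ such that $s:=kL-lL'$ satisfies
$|s|\le\tau/8$. Since $L,L'\ge\tau/4$, we have $l\ge1$ and $l/k\le CT$. Define
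\[
L'':=lL'/k=L-s/k .
\]

Let $x\in B(y,R/2)$. If $C_2$ is large, then by induction the first $k$ iterates of $x$ under
$\varphi_L$, and the first $l$ under $\varphi_{L'}$, remain in $B(y,R)$. Hence
\begin{equation}\label{e:iter}
|u_{kL}(x)|\le k\eta,\qquad |u_{lL'}(x)|\le l\eta' .
\end{equation}
It follows that $|u_s(\varphi_{lL'}(x))|\le(k+l)\eta$, and \eqref{e:short} gives $|s|\le CT^2\eta$.
This is the first claim. Together with \eqref{e:gron}, it shows that on $B(y,R)$
\[
|u_{L''}|\le e^{CT}\eta,\qquad |du_{L''}|\le e^{-C_2T}+e^{CT}\eta .
\]

Put $x_j:=\varphi_{jL''}(x)$ and $v_j:=x_{j+1}-x_j=u_{L''}(x_j)$. For large $C_2$, the points
$x_0,\dots,x_k$ lie in $B(y,3R/4)$, consecutive ones are joined by minimizing geodesics inside
$B(y,R)$, and
\[
|v_{j+1}-v_j|\le C\sup_{B(y,R)}|du_{L''}|\;|v_j|\le\frac{|v_j|}{4k},\qquad 0\le j<k .
\]
Thus $|v_j-v_0|\le(e^{1/4}-1)|v_0|\le|v_0|/2$ for $j\le k$. Summing over $j<k$ and using
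$kL''=lL'$ and \eqref{e:iter}, we find
\[
\tfrac12k|v_0|\le|x_k-x_0|=|u_{lL'}(x)|\le l\eta'.
\]
Hence $|u_{L''}(x)|=|v_0|\le 2l\eta'/k\le CT\eta'$.
\end{proof}

We now move an approximate period across $X$ in steps of length $r$. Set $C_3:=C_1+C_2$. By
Lemma~\ref{l:root}, the error after each step is controlled by Lemma~\ref{l:local} at the new point,
so it does not accumulate.

\begin{proposition}\label{p:spread}
There is $C_4\ge C_1$ such that the following holds. Suppose that $r\le e^{-C_4T}$ and that the flow
is $(T,r)$-closing. If $L\in[\tau/2,T+1]$ and $|u_L|\le e^{C_3T}r^2$ on some ball $B(y_0,r)$, then
$|u_L|\le e^{C_4T}r$ on all of $X$.
\end{proposition}

\begin{proof}
Let $y\in X$. Choose points $y_0,y_1,\dots,y_J=y$ with $d(y_j,y_{j+1})\le r$ and $J\le C/r$. We
construct times $L_0=L,L_1,\dots,L_J\in[\tau/4,T+2]$ such that
\begin{equation}\label{e:chain}
|u_{L_j}|\le e^{C_3T}r^2\ \text{ on }B(y_j,r),\qquad |L_{j+1}-L_j|\le e^{CT}r^2,
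\end{equation}
where $C$ does not depend on $j$ or $C_4$.

Suppose that $L_j$ has been found. By \eqref{e:taylor}, on $B(y_{j+1},2r)$ we have
$|u_{L_j}|\le e^{CT}r^2$ and $|du_{L_j}|\le e^{CT}r$, and we may take $C\ge C_1$. Let $L'$ be the time
given by Lemma~\ref{l:local} at $y_{j+1}$. For large $C_4$, Lemma~\ref{l:root} applies to $L_j$ and
$L'$ with
\[
R=2r,\qquad \eta=e^{CT}r^2,\qquad \eta'=e^{C_1T}r^2 .
\]
Take $L_{j+1}:=L''$. Then \eqref{e:chain} holds, since $C_2Te^{C_1T}\le e^{C_3T}$. Moreover,
$|L_{j+1}-L|\le Je^{CT}r^2\le e^{CT}r\le\tau/4$, so $L_{j+1}\in[\tau/4,T+2]$.

Finally, $|u_L(y)|\le|u_{L_J}(y)|+C|L_J-L|\le e^{CT}r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:wadsley}]
The flow is $(T,r)$-closing with $r=\delta^{1/2}$. Take the time $L$ given by Lemma~\ref{l:local} at
any point, and apply Proposition~\ref{p:spread}.
\end{proof}

\section{Non-self looping sets and eigenvalue counts}\label{s:ana}

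In this section $P$ is as in Theorem~\ref{t:window}, and $\{\phi_j\}$ is an orthonormal basis with
$P\phi_j=\lambda_j\phi_j$. We show that one orbit which stays away from its starting point produces
many eigenvalues in a short window.

\begin{proposition}\label{p:count}
There are an absolute constant $K>0$ and a constant $C_*\ge1$ such that the following holds. Let
$T\ge1$, $0<\delta\le1$ and $R:=e^T/\delta$. Suppose that some $\rho_0\in\Sigma$ satisfies
$d(\varphi_t(\rho_0),\rho_0)>\delta$ for all $t\in[\tau,T]$. Then
\[
N(\lambda;K/T)\ge R^{-C_*}\lambda^{n-1}\qquad\text{for all }\lambda\ge R^{C_*}.
\]
\end{proposition}

Since powers of $R$ may be lost, the classical calculus suffices. We recall what is needed; see
\cite{Ho68,DG} and \cite[Section~29.1]{Ho85}. Fix a continuous linear map
$\Op:C^\infty(\Sigma)\to\Psi^0(M)$ such that the principal symbol of $\Op(a)$ is the extension of $a$
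that is homogeneous of degree zero. Write $\|\cdot\|_{-1}$ for the operator norm from $H^{-1}$ to
$L^2$. There is an integer $\nu$ such that, for real $a,b$ and with $|a|_\nu:=\|a\|_{C^\nu}$,
\begin{gather}
\|\ad_P^k A\|_{L^2\to L^2}+\|A\|_{H^{-1}\to H^{-1}}\le C|a|_\nu,
\qquad A\in\{\Op(a),\Op(a)^*\},\quad 0\le k\le n,\label{e:bdd}\\
\|\Op(a)\Op(b)^*-\Op(ab)\|_{-1}+\|\Op(b)^*\Op(a)-\Op(ab)\|_{-1}\le C|a|_\nu|b|_\nu,\label{e:prod}\\
\|i[P,\Op(a)]-\Op(H_pa)\|_{-1}\le C|a|_\nu .\label{e:comm}
\end{gather}
Integrating the $s$-derivative of $e^{isP}\Op(a\circ\varphi_{t-s})e^{-isP}$, and using \eqref{e:comm}
and $|a\circ\varphi_s|_\nu\le Ce^{C|s|}|a|_\nu$, gives Egorov's theorem in the form
\begin{equation}\label{e:egorov}
\|e^{itP}\Op(a)e^{-itP}-\Op(a\circ\varphi_t)\|_{-1}\le Ce^{C|t|}|a|_\nu .
\end{equation}
The short time parametrix for $e^{-itP}$ gives
\begin{equation}\label{e:unit}
N(\mu;1)\le C\langle\mu\rangle^{n-1},\qquad\mu\in\R .
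\end{equation}
It also gives the following, provided $\tau$ is small. If $\hat\chi$ is smooth and supported in
$[-2\tau,2\tau]$, where $\hat\chi(t)=\int e^{-its}\chi(s)\,ds$, then for $\lambda\ge1$
\begin{equation}\label{e:weyl}
\sum_j\chi(\lambda-\lambda_j)\langle\Op(a)\phi_j,\phi_j\rangle
=\frac{\hat\chi(0)\lambda^{n-1}}{(2\pi)^n}\int_\Sigma a\,d\mu_\Sigma
+O\big(\lambda^{n-2}|a|_\nu\|\hat\chi\|_{C^\nu}\big).
\end{equation}
Here $\mu_\Sigma$ is the Liouville measure. The stated dependence of the remainder on $a$ and
$\hat\chi$ follows, after increasing $\nu$, from the estimate for fixed $a$ and $\hat\chi$ and the
uniform boundedness principle for bilinear forms on Fr\'echet spaces.

\begin{proof}[Proof of Proposition~\ref{p:count}]
Let $r:=\delta e^{-C'T}$ with $C'$ a large constant. By the hypothesis and \eqref{e:gron},
\begin{equation}\label{e:nonloop}
\varphi_t(B(\rho_0,r))\cap B(\rho_0,r)=\emptyset,\qquad\tau\le|t|\le T .
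\end{equation}
Choose a real $b\in C_c^\infty(B(\rho_0,r))$ with $|b|_\nu\le R^C$ and
$\int b^2\,d\mu_\Sigma\ge R^{-C}$, and put $A:=\Op(b)$.

Fix a real Schwartz function $\psi\not\equiv0$ with $\hat\psi$ supported in $(-\frac12,\frac12)$.
Choose $K$ so large that $f(s):=(1-s^2/K^2)\psi(s)^2$ has positive integral. Then $\hat f$ is
supported in $(-1,1)$, $\hat f(0)>0$, and $f\le0$ outside $[-K,K]$. By \eqref{e:bdd},
\begin{equation}\label{e:S}
S:=T\sum_jf\big(T(\lambda-\lambda_j)\big)\|A\phi_j\|^2\le R^C\,N(\lambda;K/T).
\end{equation}
It remains to bound $S$ from below. We may assume that $\lambda\ge4$. Let
$\zeta\in C_c^\infty((-2\tau,2\tau))$ equal $1$ on $[-\tau,\tau]$. Write $Tf(Ts)=\chi(s)+F(s)$, where
\[
\hat\chi(t)=\zeta(t)\hat f(t/T),\qquad \hat F(t)=(1-\zeta(t))\hat f(t/T),
\]
and split $S=S_\chi+S_F$ accordingly.

\emph{Short times.} The functions $\hat\chi$ form a bounded set in $C_c^\infty$ for $T\ge1$. By
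\eqref{e:prod} and \eqref{e:unit}, replacing $A^*A$ by $\Op(b^2)$ changes $S_\chi$ by
$O(R^C\lambda^{n-2})$. So \eqref{e:weyl} gives
\begin{equation}\label{e:Schi}
S_\chi=\frac{\hat f(0)\lambda^{n-1}}{(2\pi)^n}\int_\Sigma b^2\,d\mu_\Sigma+O(R^C\lambda^{n-2}).
\end{equation}

\emph{Long times.} The function $\hat F$ is supported in $\{\tau\le|t|\le T\}$ and has uniformly
bounded derivatives, so $|F(s)|\le CT\langle s\rangle^{-2n}$. Expanding $A\phi_j$ in the basis
$\{\phi_k\}$, we obtain $S_F=\sum_kI_k$ with
\[
I_k:=\sum_jF(\lambda-\lambda_j)|\langle A^*\phi_k,\phi_j\rangle|^2
=\frac1{2\pi}\int\hat F(t)e^{it\lambda}\langle Ae^{-itP}A^*\phi_k,\phi_k\rangle\,dt .
\]
We bound $I_k$ in two ways. For $\tau\le|t|\le T$ we have $(b\circ\varphi_t)\,b=0$, by
\eqref{e:nonloop}. Hence \eqref{e:bdd}, \eqref{e:prod} and \eqref{e:egorov} give
$\|Ae^{-itP}A^*\|_{-1}\le R^C$, and so
\begin{equation}\label{e:I1}
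|I_k|\le R^C\langle\lambda_k\rangle^{-1}.
\end{equation}
Next, $(P-\lambda_k)^nA^*\phi_k=(\ad_P^nA^*)\phi_k$, so \eqref{e:bdd} gives
$\sum_j\langle\lambda_j-\lambda_k\rangle^{2n}|\langle A^*\phi_k,\phi_j\rangle|^2\le R^C$. Since
$\langle\lambda-\lambda_k\rangle\le2\langle\lambda-\lambda_j\rangle\langle\lambda_j-\lambda_k\rangle$,
it follows that
\begin{equation}\label{e:I2}
|I_k|\le R^C\langle\lambda-\lambda_k\rangle^{-2n}.
\end{equation}
Use \eqref{e:I1} when $|\lambda_k-\lambda|\le\lambda^{1/2}$ and \eqref{e:I2} otherwise. With
\eqref{e:unit}, this yields
\begin{equation}\label{e:SF}
|S_F|\le R^C\Big(\lambda^{n-3/2}+\sum_{l\ge\lambda^{1/2}-1}(\lambda+l)^{n-1}l^{-2n}\Big)
\le R^C\lambda^{n-3/2}.
\end{equation}
If $\lambda\ge R^{C_*}$ with $C_*$ large, then \eqref{e:Schi} and \eqref{e:SF} give
$S\ge R^{-C}\lambda^{n-1}$. The proposition now follows from \eqref{e:S}.
\end{proof}

\section{Arbitrary manifolds: Proof of Theorems \ref{t:all} and \ref{t:window}}\label{s:all}

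From now on we use Section~\ref{s:dyn} with $X=\Sigma$ and $V=H_p$, and we write $\|u_t\|_\infty$ for
the supremum of $|u_t|$ over $\Sigma$. We take $\tau$ small enough for both preceding sections.

\begin{proof}[Proof of Theorem~\ref{t:window}]
Let $C_0$ be as in Theorem~\ref{t:wadsley}, and let $K,C_*$ be as in Proposition~\ref{p:count}. Set
\[
\kappa:=\frac{\e}{5C_*},\qquad c:=\frac{\kappa}{C_0},\qquad\delta:=\lambda^{-4\kappa}.
\]
Then $e^T\le e^{C_0T}\le\lambda^\kappa$, so $(e^T/\delta)^{C_*}\le\lambda^\e\le\lambda$. Since
$N(\lambda;K/T)<\lambda^{n-1-\e}$, Proposition~\ref{p:count} shows that every $\rho\in\Sigma$
satisfies $d(\varphi_t(\rho),\rho)\le\delta$ for some $t\in[\tau,T]$. Also $\delta\le e^{-C_0T}$. So
Theorem~\ref{t:wadsley} applies, and $e^{C_0T}\delta^{1/2}\le\lambda^{-\kappa}$.
\end{proof}

We record a consequence. Fix $0<\e<1$ and $W\ge K/c$. If $\lambda\ge e^{W/K}$ and
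$N(\lambda;W/\log\lambda)<\lambda^{n-1-\e}$, then Theorem~\ref{t:window} with $T=(K/W)\log\lambda$
gives a time $L$ such that
\begin{equation}\label{e:bad}
\frac\tau2\le L\le\frac KW\log\lambda+1,\qquad \|u_L\|_\infty\le\lambda^{-\kappa}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t:all}]
We may assume that $\e<1$. Let $W\ge K/c$ be so large that $a:=\kappa W/(2K)$ is large compared with
the constants of Section~\ref{s:dyn}. Suppose that for every large $\mu$ there is
$\lambda\in[\mu,\mu^2]$ with $N(\lambda;W/\log\lambda)<\lambda^{n-1-\e}$. We show that the flow is
then periodic.

Apply \eqref{e:bad} with $\mu=e^{Wi/(2K)}$. For every large integer $i$, we obtain
$L_i\in[\tau/2,i+1]$ with $\|u_{L_i}\|_\infty\le e^{-ai}$. Fix a large $i_0$ and put
$t_{i_0}:=L_{i_0}$. We construct times $t_i$, $i\ge i_0$, such that
\begin{equation}\label{e:ti}
\|u_{t_i}\|_\infty\le C_2\,i\,e^{-ai},\qquad|t_{i+1}-t_i|\le e^{-ai/2}.
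\end{equation}
If $i_0$ is large, the second inequality keeps all $t_i$ in $[\tau/4,i_0+2]$.

Suppose that $t_i$ has been found, and let $T=i+1$. By \eqref{e:taylor} with $r=e^{-ai/2}$, we have
$|du_{t_i}|\le e^{CT-ai/2}\le e^{-C_2T}$ everywhere. Therefore Lemma~\ref{l:root} applies at every
$y\in\Sigma$ with
\[
L=t_i,\qquad L'=L_{i+1},\qquad R=r_0,\qquad\eta=C_2\,i\,e^{-ai},\qquad\eta'=e^{-a(i+1)}.
\]
The resulting time $t_{i+1}:=L''$ does not depend on $y$, and it satisfies \eqref{e:ti}. The times
$t_i$ converge to some $t_\infty\ge\tau/4$ with $u_{t_\infty}\equiv0$. So all geodesics are closed,
contrary to the hypothesis.

Hence there are $\mu_k\to\infty$ such that \eqref{e:count}, with $C=W$, holds on $[\mu_k,\mu_k^2]$.
Every subinterval of $[\mu_k,\mu_k^2]$ of length $2W/\log\mu_k$ then contains an eigenvalue. Thus
$D(\mu_k^2)\ge\mu_k^2\log\mu_k/(8W)$ for large $k$.
\end{proof}

\section{Rapidly recurrent flows: Proof of Theorem \ref{t:main}}\label{s:rapid}

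\begin{definition}\label{d:rapid}
The flow is \emph{rapidly recurrent} if there are times $L_j\ge1$, $j=1,2,\dots$, with
$\|u_{L_j}\|_\infty\le e^{-jL_j}$.
\end{definition}

\begin{lemma}\label{l:rapid}
If the flow is not rapidly recurrent, then for every $\e>0$ there is $C>0$ such that \eqref{e:count}
holds for all large $\lambda$.
\end{lemma}

\begin{proof}
Suppose that the conclusion fails for some $\e$, which we may take in $(0,1)$. Given $j$, let
$W\ge\max(K/c,\,2jK/\kappa)$. There are arbitrarily large $\lambda$ for which \eqref{e:bad} holds with
some $L$. Put $k:=\lceil1/L\rceil\le2/\tau+1$ and $L_j:=kL$. Then
$1\le L_j\le(K/W)\log\lambda+2$, and for large $\lambda$
\[
\|u_{L_j}\|_\infty\le k\lambda^{-\kappa}\le e^{-2j}\lambda^{-\kappa/2}\le e^{-jL_j}.\qedhere
\]
\end{proof}

We use two results from contact topology.
\begin{enumerate}[label=(\roman*)]
\item Suppose that there is a positive Legendrian isotopy in $S^*M$ from a fibre to itself, where $M$
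is closed and connected and $n\ge2$. Then $\pi_1(M)$ is finite and the integral cohomology ring of the
universal cover is generated by one element. This form of the Bott--Samelson theorem is due to
Frauenfelder, Labrousse and Schlenk \cite{FLS}; see also \cite{Dah}. Positive means that $\alpha$ is
positive on the velocity of the isotopy.
\item Suppose that all closed Reeb orbits of a contact form on a closed, connected three-manifold,
including the multiply covered ones, are non-degenerate and elliptic. Then there are exactly two
simple closed orbits. This is a theorem of Hutchings and Taubes \cite{HT}.
\end{enumerate}

\begin{proposition}\label{p:rapid}
Suppose that the flow \eqref{e:flow} is rapidly recurrent. Then the following hold.
\begin{enumerate}
\item $\Lambda_{\max}=0$.
\item $\pi_1(M)$ is finite and the integral cohomology ring of the universal cover is generated by one
element.
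\item The linearized Poincar\'e map of every closed orbit has bounded powers. If one of these maps has
finite order, then the flow is periodic.
\item If $n=2$ and the flow is not periodic, then it has exactly two simple closed orbits.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $r_j:=e^{-jL_j/2}$. Since $L_j\ge1$, we have $e^{CL_j}r_j\to0$ for every fixed $C$. By
\eqref{e:taylor},
\begin{equation}\label{e:C1}
\|du_{L_j}\|_\infty\le e^{CL_j}r_j\longrightarrow0 .
\end{equation}
Hence $\sup\|d\varphi_{L_j}\|\to1$, which proves (1).

To prove (2), let $\Gamma:=\Sigma\cap T_x^*M$ be a fibre. By the Legendrian neighborhood theorem, in
the version that preserves contact forms (see \cite{Gei}), a neighborhood of $\Gamma$ is identified
with a neighborhood of the zero section in the jet space $J^1\Gamma$. Under this identification
$\alpha$ is the standard form, and $\varphi_t$ adds the constant $t$ to a jet. By \eqref{e:C1}, for
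large $j$ the Legendrian $\varphi_{L_j}(\Gamma)$ is the graph $j^1h_j$ of the one-jet of a function
$h_j$, and $\|h_j\|_{C^1}\to0$. Fix a small $\sigma\in(0,1)$ and a smooth function $\chi$ that equals
$1$ near $-\sigma$ and $0$ near $0$. Define
\[
\Gamma_t:=\begin{cases}
\varphi_t(\Gamma),&0\le t\le L_j-\sigma,\\
j^1\big(\chi(t-L_j)h_j+t-L_j\big),&L_j-\sigma\le t\le L_j .
\end{cases}
\]
This is a smooth Legendrian isotopy from $\Gamma$ to itself. It is positive as soon as
$\|\chi'\|_\infty\|h_j\|_\infty<1$. Radial projection identifies $\Sigma$ with $S^*M$, preserving the
fibres and the co-oriented contact structure. So (2) follows from (i).

To prove (3), let $\rho$ be a point of minimal period $\ell$. Since $|u_{L_j}(\rho)|\le r_j^2$, for
large $j$ we have $L_j=q_j\ell+s_j$, where $q_j\ge1$ is an integer and $|s_j|\le C_\rho r_j^2$. By
\eqref{e:gron} and \eqref{e:C1},
\[
d\varphi_\ell(\rho)^{q_j}=d\varphi_{q_j\ell}(\rho)\longrightarrow\mathrm{Id}.
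\]
So $d\varphi_\ell(\rho)$ is diagonalizable over $\mathbb C$ with eigenvalues of modulus one, and its
powers are bounded. This map is the identity on $\R H_p$ and is the linearized Poincar\'e map on
$\ker\alpha$.

Now suppose that the Poincar\'e map has finite order $q$, and let $t_0:=q\ell$. By \eqref{e:short},
$t_0>\tau$. Both $u_{t_0}$ and $du_{t_0}$ vanish at $\rho$. So there is $T_0\ge t_0$ such that
$|u_{t_0}|\le e^{C_3T_0}r^2$ on $B(\rho,r)$ for all $r\le r_0$. The flow is $(L_j+T_0,r_j)$-closing,
and $r_j\le e^{-C_4(L_j+T_0)}$ for large $j$. Proposition~\ref{p:spread} gives
\[
\|u_{t_0}\|_\infty\le e^{C_4(L_j+T_0)}r_j\longrightarrow0 .
\]
Hence $\varphi_{t_0}$ is the identity.

Finally, let $n=2$ and suppose that the flow is not periodic. By (3), the linearized Poincar\'e map of
each closed orbit is an element of $SL(2,\R)$ with bounded powers and infinite order. It is therefore
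conjugate to an irrational rotation. So all closed orbits and their iterates are non-degenerate and
elliptic, and (4) follows from (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
By Lemma~\ref{l:rapid}, it suffices to show that the geodesic flow is not rapidly recurrent. Suppose
that it is. The flow is not periodic, so parts (1)--(3) of Proposition~\ref{p:rapid} contradict each
of \textbf{B}, \textbf{C} and \textbf{D}. In case \textbf{A}, part (2) shows that $M$ is finitely
covered by the two-sphere. By the theorem of Bangert and Franks \cite{Ban,Fra}, every metric on the
two-sphere has infinitely many geometrically distinct closed geodesics. The same is then true of
$(M,g)$, which contradicts part (4).
\end{proof}

\end{document}
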